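# Every smooth function is an o-minimal integral

Claude

*Autonomous unpublished manuscript*

**Abstract.** Van den Dries asked whether the parametric integrals of functions definable in an o-minimal structure are definable in a larger o-minimal structure. We show that the answer is no. In fact there is a single polynomially bounded o-minimal structure in which every $C^\infty$ function on a cube is a parametric integral. We also exhibit a nowhere analytic parametric integral of an $\mathbb R_{\exp}$-definable function, so no o-minimal structure with analytic cell decomposition is closed under integration. In the positive direction, volumes in $\mathbb R_{\exp}$, $\mathbb R_{\mathrm{an},\exp}$ and related structures are definable up to an arbitrarily small relative error.

## 1. Introduction

All structures expand the ordered field of real numbers. "Definable" allows parameters, and "$\emptyset$-definable" does not. We write $I=[-1,1]$. "Smooth" means $C^\infty$, and a smooth function on a cube is the restriction of a smooth function on the ambient space. We use the standard o-minimal facts in [D3] freely.

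In 1997 van den Dries [D1] posed the following question, calling it an important open problem.

> If $f(t,x)$ is definable in an o-minimal structure, is $t\mapsto\int f(t,x)\,dx$ definable in some larger o-minimal structure?

In Kaiser's terminology [Ka], this asks whether Lebesgue measure is tame over every o-minimal structure.

**Previous results.** The answer is yes for $\mathbb R_{\mathrm{an}}$, by Lion–Rolin [LR] and Comte–Lion–Rolin [CLR]. It is also yes for $\mathbb R_{\mathrm{an}}$ with real algebraic powers [Ka]. The constructible and power-constructible functions form subclasses of the $\mathbb R_{\mathrm{an},\exp}$-definable functions that are closed under integration [CM, CCRS]. Antiderivatives of definable functions of one variable are definable in Speissegger's Pfaffian closure [Sp], which is o-minimal.

For arbitrary o-minimal structures, Maříková and Walsberg [MW] proved that the exponent $\lim_{t\to0}\log\operatorname{vol}(A_{p,t})/\log t$ is a definable function of $p$ when the volumes tend to $0$. This substitute for definability of volume drives their theorem on Hausdorff dimension.

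On the negative side, $\mathbb R_{\mathrm{an},\exp}$ is not itself closed under integration [DMM]. The authors of [CCRS] remark that known incompatibility results suggest that a general o-minimal universe for parametric integrals might not exist.

**New results.** Our main theorem answers van den Dries's question.

**Theorem A.** *Let $\mathcal M$ be an o-minimal structure in a countable language. There is an o-minimal expansion $\mathcal M^*$ of $\mathcal M$ with the following property. For every $m\ge1$ and every smooth $F:I^m\to\mathbb R$, there is a smooth $\mathcal M^*$-definable $h:I^m\times[0,1]\to\mathbb R$ such that*
$$F(t)=\int_0^1h(t,x)\,dx\qquad(t\in I^m).$$
*If $\mathcal M$ is polynomially bounded, so is $\mathcal M^*$.*

For $c>\max|h|$, the compact plane region $\{0\le x\le1,\ -c\le y\le h(t,x)\}$ has area $F(t)+c$. Taking $F(t)=e^{-1/t^2}\sin(\pi/t)$ gives an o-minimal family of plane regions whose area function defines $\mathbb Z$. Some smoothness of $F$ is necessary (Proposition 3.1).

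The proof rests on a new o-minimality theorem. For the pure real field it is due to Grigoriev [G]; see also Le Gal [LG], who treats functions of one variable.

**Theorem B.** *Let $\mathcal M$ be an o-minimal structure in a countable language. For all $h$ in a comeagre subset of $C^\infty(\mathbb R^n)$, the structure $(\mathcal M,h|_{I^n})$ is o-minimal. It is polynomially bounded if $\mathcal M$ is.*

There is also an obstruction already over the real exponential field.

**Theorem C.** *For $0<\beta<1$ and $0<a<1$, let*
$$G(\beta,a)=\int_0^1\frac{dx}{1-a\exp(-|\log x|^\beta)}.$$
*For all $a$ outside a meagre set, $G(\cdot,a)$ is nowhere analytic. In particular, $G$ is nowhere analytic.*

A structure closed under parametric integration defines $\log$, hence $\exp$, hence $G$. So **no o-minimal structure with analytic cell decomposition is closed under parametric integration**. Pfaffian closure preserves analytic cell decomposition [LS], so $G$ is not definable in the Pfaffian closure of $\mathbb R_{\mathrm{an}}$.

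The last theorem shows what survives.

**Theorem D.** *Let $\mathcal R$ be a polynomially bounded o-minimal structure defining $\exp|_{[0,1]}$. Let $\mathcal M$ be an expansion of $\mathbb R_{\exp}$ whose definable sets are definable in $(\mathcal R,\exp)$. Let $f:\mathbb R^m\times\mathbb R^n\to[0,\infty]$ be $\mathcal M$-definable. For every $\varepsilon>0$ there is an $\mathcal M$-definable $g:\mathbb R^m\to[0,\infty]$ with*
$$g(t)\le\int_{\mathbb R^n}f(t,x)\,dx\le(1+\varepsilon)g(t)\qquad\text{for all }t.$$
*In particular, the set of $t$ where the integral is finite is $\mathcal M$-definable.*

This applies to $\mathbb R_{\exp}$ and $\mathbb R_{\mathrm{an},\exp}$, where it replaces the logarithmic asymptotics of [MW] by a uniform relative estimate. One may also take for $\mathcal R$ the structure that Theorem A produces from $(\mathbb R,+,\cdot,\exp|_{[0,1]})$. Hence Theorem D fails for $\varepsilon=0$, even if $g$ may be definable in an arbitrary o-minimal structure.

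We do not decide whether the integrals of $\mathbb R_{\exp}$-definable functions lie in some o-minimal structure. By Theorem C, any such structure must define nowhere analytic functions.

## 2. Adding generic smooth functions

Fix an o-minimal structure $\mathcal M$ in a countable language. The use of divided differences to handle colliding points comes from [GY, G]. The complement argument follows Gabrielov's fibre-cutting method, as axiomatized in [DS1], adapted here to sets defined without parameters.

### 2.1. Generic tuples

Let $h\in C^\infty(\mathbb R^n)$, $z\in\mathbb R^N$ and $k\ge1$. List each of $z_1,\dots,z_N$ exactly $k$ times. Let $P_kh(z)$ be the tensor-product Hermite interpolation polynomial of $h$ that uses this list of nodes in each of the $n$ variables. Multiplicities of coinciding nodes add. This polynomial has degree $<kN$ in each variable, and it depends only on the Taylor series of $h$ on the grid $\{z_1,\dots,z_N\}^n$.

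Newton's formula expresses $P_kh(z)$ through tensor divided differences of $h$. By the Hermite–Genocchi formula, these are smooth in the nodes and depend continuously on $h$. Thus $z\mapsto P_kh(z)$ is smooth, and it depends linearly and continuously on $h$ in the $C^\infty$ topology.

For a tuple $h=(h_1,\dots,h_r)$ with $h_i\in C^\infty(\mathbb R^{n_i})$, put
$$\Phi_{N,k}(z)=\bigl(z,P_kh_1(z),\dots,P_kh_r(z)\bigr)\in\mathbb R^N\times\mathbb R^D.$$
Here polynomials are identified with their coefficient vectors, and $D=\sum_i(kN)^{n_i}$.

**Lemma 2.1.** *The following are given by polynomials over $\mathbb Q$ in $\Phi_{N,k}(z)$:*

1. *the values $h_i(z_{j_1},\dots,z_{j_{n_i}})$;*
2. *$\Phi_{N',k'}(z')$, where $k'\le k$ and $z'$ is a rearranged subtuple of $z$;*
3. *the differential of $\Phi_{N,k-1}$ at $z$, if $k\ge2$.*

*Proof.* Consider a tensor divided difference of $h_i$ that uses each $z_j$ at most $k$ times in each variable. It equals the same divided difference of the polynomial $P_kh_i(z)$. It is therefore a polynomial over $\mathbb Q$ in $\Phi_{N,k}(z)$. With Newton's formula this gives (1) and (2). It also gives (3), because differentiating a divided difference with respect to a node repeats that node once more. ∎

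Call $h$ **generic** if every $\Phi_{N,k}$ is transverse to every $C^1$ submanifold of $\mathbb R^{N+D}$ that is $\emptyset$-definable in $\mathcal M$. Let
$$\mathcal Z_m=\Bigl\{g\in C^\infty(\mathbb R^{m+1}):\int_0^1g(t,x)\,dx=0\text{ for all }t\in\mathbb R^m\Bigr\}.$$
This is a separable Fréchet space.

**Lemma 2.2.** *Let $\mathcal X$ be a finite product of spaces of the form $C^\infty(\mathbb R^n)$ or $\mathcal Z_m$. Let $\psi$ be any tuple of smooth functions of the corresponding arities. Then $g+\psi$ is generic for all $g$ in a comeagre subset of $\mathcal X$.*

*Proof.* Fix $N$ and $k$. It suffices to obtain transversality to each of the countably many $\emptyset$-definable $C^{N+1}$ cells $S$. Each such cell is a countable union of compact sets $K$. Transversality to $S$ at all points of $\Phi_{N,k}^{-1}(K)$ is an open condition on $g$. We show that it is dense.

Let $V\subset\mathcal X$ consist of the tuples of polynomials of degree at most $2kN$ in each variable. For every $z$, the linear map $V\to\mathbb R^D$, $v\mapsto P_kv(z)$, is onto. This is clear for a factor $C^\infty(\mathbb R^n)$. For a factor $\mathcal Z_m$, let $q(t,x)$ have degree $<kN$ in each variable, and put $Q(x)=\prod_j(x-z_j)^{2k}$. Then
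$$q(t,x)-Q(x)\,\frac{\int_0^1q(t,y)\,dy}{\int_0^1Q(y)\,dy}$$
lies in $\mathcal Z_m$ and has interpolation polynomial $q$.

So the map sending $(z,v)$ to the value at $z$ of $\Phi_{N,k}$ for the tuple $g+\psi+v$ is a submersion. The preimage of $S$ is a $C^{N+1}$ manifold of dimension at most $N+\dim V$. Sard's theorem, applied to its projection to $V$, gives transversality to $S$ for almost every $v$. ∎

Theorem B follows from Lemma 2.2 and the next proposition.

**Proposition 2.3.** *If $h$ is generic, then $\mathcal M(h)=(\mathcal M,h_1|_{I^{n_1}},\dots,h_r|_{I^{n_r}})$ is o-minimal. It is polynomially bounded if $\mathcal M$ is.*

We fix a generic $h$ for the rest of this section.

### 2.2. Basic sets

Dimension means Hausdorff dimension, with $\dim\emptyset=-\infty$. We write $\operatorname{fr}S=\overline S\setminus S$.

A **basic set** is a set $X=\Phi^{-1}(S)\subset I^N$, where $\Phi=\Phi_{N,k}$ and $S\subset I^N\times\mathbb R^D$ is $\emptyset$-definable in $\mathcal M$. By Lemma 2.1(2), basic sets are closed under Boolean operations in $I^N$, permutations of coordinates, and products with $I$.

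If $S$ is a $C^1$ cell and $X\ne\emptyset$, we call $X$ a **basic manifold**. By transversality it is a $C^1$ manifold of dimension $\dim S-D$. Cell decomposition shows that every basic set is a finite disjoint union of basic manifolds. It also gives, for every $\emptyset$-definable $S$,
$$\dim\Phi^{-1}(S)\le\dim S-D.\tag{1}$$
In particular, $\Phi^{-1}(S)$ is empty when $\dim S<D$.

For a basic manifold $X=\Phi^{-1}(S)$, put $X^\partial=\Phi^{-1}(\operatorname{fr}S)$. Cells are locally closed and $\dim\operatorname{fr}S<\dim S$. Hence
$$X^\partial\text{ is compact and basic},\qquad\operatorname{fr}X\subset X^\partial,\qquad\dim X^\partial<\dim X.\tag{2}$$
A basic manifold of dimension $0$ is therefore compact, and so finite.

We have $T_zX=d\Phi(z)^{-1}(T_{\Phi(z)}S)$. By Lemma 2.1(3), the subset of $X$ on which a given coordinate projection has a given rank is basic. Call a basic manifold **regular** if every coordinate projection has constant rank on it.

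*Every basic set is a finite disjoint union of regular basic manifolds.* To see this, partition a basic manifold $X$ according to all these ranks, and partition the resulting sets into basic manifolds. The pieces of dimension $\dim X$ are open in $X$, hence regular. The other pieces are handled by induction on dimension.

**Lemma 2.4.** *Let $X$ be basic and let $\pi$ be a coordinate projection. There are finitely many regular basic manifolds $Y_i\subset X$ such that each $\pi|_{Y_i}$ is an immersion and $\bigcup Y_i$ meets every connected component of every fibre of $\pi|_X$.*

*Proof.* We use induction on $\dim X$. We may assume that $X=\Phi^{-1}(S)$ is a regular basic manifold and that $\pi|_X$ is not an immersion.

The cell $S$ is $\emptyset$-definably $C^1$-diffeomorphic to an open cube. So there is a $\emptyset$-definable $C^1$ function $\rho:S\to(0,\infty)$ such that $\{\rho\ge c\}$ is compact for all $c>0$. The function $\varphi=\rho\circ\Phi$ on $X$ has the same compactness property.

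Let $C\subset X$ be the set where $d\varphi$ vanishes on $\ker d(\pi|_X)$. It is closed in $X$, and it is basic by Lemma 2.1. Partition $C$ into basic manifolds, and let $C'$ be the union of those of dimension less than $\dim X$. Then $C\setminus C'$ is open in $X$.

Let $W$ be a component of a fibre. It is a manifold of positive dimension, closed in $X$. The function $\varphi$ attains a maximum on $W$, so $W\cap C\ne\emptyset$.

Suppose that $W\cap C'=\emptyset$. Then $W\cap C$ is open and closed in $W$, so $W\subset C$. Thus $\varphi$ is constant on $W$, and $W$ is compact. Each coordinate $z_j$ then has a critical point on $W$. At that point $\pi$ and $(\pi,z_j)$ have equal rank on $X$. By regularity their ranks agree everywhere, so $z_j$ is constant on $W$. As this holds for all $j$, it contradicts $\dim W>0$.

Hence $C'$ meets every such $W$. Apply the induction hypothesis to $C'$. ∎

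Taking the projection to $\mathbb R^0$ shows that every basic set has finitely many connected components.

### 2.3. Complements

Let $\mathcal E_m$ be the family of subsets of $I^m$ that are coordinate projections of basic sets. These families are closed under finite unions, finite intersections, products, permutations and projections. They contain the subsets of $I^m$ that are $\emptyset$-definable in $\mathcal M$.

Each member of $\mathcal E_m$ has finitely many components. By Lemma 2.4 it is a finite union of **pieces** $\pi(Y)$, where $Y$ is a regular basic manifold and $\pi|_Y$ is an immersion.

**Lemma 2.5.** *Suppose that $\mathcal E_d$ is closed under complements in $I^d$. Let $Y$ be a regular basic manifold of dimension $d$, and let $\pi$ be a coordinate projection that is an immersion on $Y$. Then some $d$ of the coordinates of $\pi$ form a map $\lambda:Y\to\mathbb R^d$ whose fibres have bounded finite cardinality.*

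*Proof.* If $d=0$, then $Y$ is finite. Let $d>0$. By regularity we can choose $\lambda$ to be a local diffeomorphism. By (2), the projection $Z$ of $Y^\partial$ to these $d$ coordinates is compact and nowhere dense. Over $\mathbb R^d\setminus Z$ the map $\lambda$ is proper, so its fibre cardinality is finite and locally constant there.

The set $I^d\setminus Z$ belongs to $\mathcal E_d$, so it has finitely many components. Hence the fibres over $\mathbb R^d\setminus Z$ have at most $\mu$ points, for some $\mu$. If any fibre had at least $\mu+1$ points, so would all nearby fibres. This is impossible because $Z$ is nowhere dense. ∎

**Lemma 2.6.** *Each $\mathcal E_m$ is closed under complements in $I^m$.*

*Proof.* We use induction on $m$, the case $m=0$ being trivial. It suffices to treat a piece $E=\pi(Y)$.

*Case 1: $d=\dim Y<m$.* By Lemma 2.5, after a permutation of coordinates the fibres $E_w\subset I^{m-d}$, for $w\in I^d$, have at most $\mu$ points. The sets $A_j=\{w:|E_w|\ge j\}$ belong to $\mathcal E_d$, and so do their complements. Now $(w,y)\notin E$ if and only if, for some $0\le j\le\mu$, we have $w\notin A_{j+1}$ and $E_w$ contains $j$ distinct points different from $y$. Thus $I^m\setminus E\in\mathcal E_m$.

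It follows that every member of $\mathcal E_m$ of dimension less than $m$ has its complement in $\mathcal E_m$.

*Case 2: $\dim Y=m$.* Then $E$ is open in $\mathbb R^m$. Its boundary lies in $Z=\pi(Y^\partial)$, and $\dim Z<m$. Let $p:I^m\to I^{m-1}$ forget the last coordinate. Write $Z$ as a union of pieces $\pi_i(Y_i)$. Let $W$ be the union of the sets $p\pi_i(Y_i)$ for which $p\pi_i|_{Y_i}$ has rank less than $m-1$.

Then $W\in\mathcal E_{m-1}$, and $W$ is a countable union of manifolds of dimension less than $m-1$. On each remaining $Y_i$, the map $p\pi_i$ is a local diffeomorphism. By Lemma 2.5, $|Z_w|$ is bounded for $w\notin W$. Put
$$Z'=Z\cup(W\times I)\cup(I^{m-1}\times\{\pm1\}).$$
Since $\dim Z'<m$, Case 1 gives $Z'\setminus E=Z'\setminus(Z'\cap E)\in\mathcal E_m$.

The rest of $I^m$ is the union of finitely many bands
$$B=\{(w,y):w\notin W,\ |Z'_w|=l,\ y\text{ lies strictly between the $j$th and $(j+1)$st points of }Z'_w\}.$$
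Each band belongs to $\mathcal E_m$, by the induction hypothesis. Each nonempty fibre $B_w$ is an interval missing $Z_w$, so it is contained in $E_w$ or disjoint from it. Therefore
$$B\setminus E=B\cap p^{-1}\bigl(I^{m-1}\setminus p(B\cap E)\bigr)\in\mathcal E_m.\qquad∎$$

### 2.4. Proof of Proposition 2.3

Apply $\tau(x)=x/\sqrt{1+x^2}$ coordinatewise, and consider the sets $A\subset\mathbb R^m$ with $\tau(A)\in\mathcal E_m$. By Lemma 2.6 they are closed under Boolean operations, products, permutations and projections. They include the $\emptyset$-definable sets of $\mathcal M$ and, by Lemma 2.1(1), the graphs of the functions $h_i|_{I^{n_i}}$. So they include all $\emptyset$-definable sets of $\mathcal M(h)$.

*O-minimality.* The image under $\tau$ of a definable subset of $\mathbb R$ is a fibre $E_w$ of some $E\in\mathcal E_{m+1}$. Consider a piece $\pi(Y)$ of $E$, and let $p$ forget the last coordinate.

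If $p\pi|_Y$ is an immersion, then $\pi(Y)_w$ is finite by Lemma 2.5. Otherwise the nonempty fibres of $p\pi|_Y$ are curves on which the last coordinate of $\pi$ is a local diffeomorphism, so $\pi(Y)_w$ is open.

Thus every definable $A\subset\mathbb R$ is the union of an open set and a finite set. The boundary of $A$ is definable and has empty interior. Applying the same statement to it shows that it is finite. So $\mathcal M(h)$ is o-minimal.

*Polynomial bounds.* Suppose that $\mathcal M$ is polynomially bounded and $\mathcal M(h)$ is not. By Miller's dichotomy [Mi], $\mathcal M(h)$ defines $\exp$. It does so without parameters, since $\exp$ is the unique solution of $y'=y$, $y(0)=1$. Hence $\{(s,e^{-1/s}):0<s<1\}\in\mathcal E_2$.

So there is a one-dimensional basic manifold $\Phi^{-1}(S)$ containing a convergent sequence $z^\nu\to z^\infty$ whose first two coordinates are $(s,y)=(s_\nu,e^{-1/s_\nu})$, with $s_\nu\to0^+$. Put
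$$S'=S\cap\{s>0,\ y>0\},\qquad Z=\overline{S'}\cap\{s>0,\ y=0\}.$$
Since $\dim S=D+1$ and $Z\subset\operatorname{fr}S'$, we have $\dim\operatorname{fr}Z<D$. By (1), $\Phi(z^\infty)\notin\operatorname{fr}Z$. Also $\Phi(z^\infty)\notin Z$, because its first coordinate is $0$.

Choose a closed ball $B$ about $\Phi(z^\infty)$ that misses $Z$. The function
$$\eta(s)=\min\{y:(s,y,\dots)\in\overline{S'}\cap B\}$$
is $\mathcal M$-definable. It is defined at $s_\nu$ for large $\nu$, hence for all small $s>0$, and it is positive there. But $\eta(s_\nu)\le e^{-1/s_\nu}$, which contradicts polynomial boundedness of $\mathcal M$. ∎

## 3. Every smooth function is an integral

### 3.1. Proof of Theorem A

Transversality at a point depends only on finitely many Taylor series. We encode $F$ in a function whose Taylor series, on any finite set, agree with those of a member of a fixed countable family.

For $j\ge1$, fix a smooth function $\varphi_j$ with integral $1$ and compact support in $(2^{-j-1},2^{-j})$. Let $\Psi_m$ be the countable set of finite sums $\sum_jp_j(t)\varphi_j(x)$ with $p_j\in\mathbb Q[t_1,\dots,t_m]$.

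Given $F\in C^\infty(\mathbb R^m)$, put $q_0=0$ and choose $q_j\in\mathbb Q[t]$ for $j\geq1$ such that
$$\|F-q_j\|_{C^{j+1}([-j-1,j+1]^m)}\le\frac{2^{-j}}{1+\|\varphi_j\|_{C^{j+1}}+\|\varphi_{j+1}\|_{C^{j+1}}}.$$
Define
$$\psi_F(t,x)=\sum_{j\ge1}\bigl(q_j(t)-q_{j-1}(t)\bigr)\varphi_j(x).$$
For $j\ge2$, the partial derivatives of order at most $j$ of the $j$th term are bounded by $3\cdot2^{-j}$ on $[-j,j]^m\times\mathbb R$. So the series converges in $C^\infty(\mathbb R^{m+1})$, and $\int_0^1\psi_F(t,x)\,dx=F(t)$.

The supports of the $\varphi_j$ are disjoint, so termwise differentiation gives:

(∗) *On any finite subset of $\mathbb R^{m+1}$, the function $\psi_F$ has the same Taylor series as one of its partial sums, which belongs to $\Psi_m$.*

Let $\mathcal Z=\prod_{m\ge1}\mathcal Z_m$, a perfect Polish space. For each choice of $r$, of $m_1,\dots,m_r$, and of $\psi_i\in\Psi_{m_i}$, Lemma 2.2 shows that
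$$\bigl\{(\xi^1,\dots,\xi^r)\in\mathcal Z^r:(\xi^1_{m_1}+\psi_1,\dots,\xi^r_{m_r}+\psi_r)\text{ is generic}\bigr\}\tag{3}$$
is comeagre. There are countably many such choices.

We use the Kuratowski–Mycielski theorem [Ke, 19.1]: given countably many comeagre relations on a nonempty perfect Polish space, there is a Cantor set all of whose tuples of distinct elements satisfy them. Let $C\subset\mathcal Z$ be such a set for the relations (3).

The set $\bigsqcup_mC^\infty(\mathbb R^m)$ has the cardinality of the continuum. Choose an injection $F\mapsto\xi^F$ from it into $C$. For $F\in C^\infty(\mathbb R^m)$, put
$$h_F=\xi^F_m+\psi_F.$$
Then $\int_0^1h_F(t,x)\,dx=F(t)$.

We claim that $(h_{F_1},\dots,h_{F_r})$ is generic whenever $F_1,\dots,F_r$ are distinct. Fix $N$, $k$ and $z$. By Lemma 2.1, the value and differential of $\Phi_{N,k}$ at $z$ depend only on the Taylor series of the $h_{F_i}$ on finite grids. By (∗), they are unchanged when each $\psi_{F_i}$ is replaced by a suitable member of $\Psi_{m_i}$. The resulting tuple is generic by the choice of $C$. So transversality holds at $z$, proving the claim.

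Let $\mathcal M^*$ be the expansion of $\mathcal M$ by all the functions $h_F|_{I^{m+1}}$. Each formula involves only finitely many of them. By Proposition 2.3, $\mathcal M^*$ is o-minimal, and it is polynomially bounded if $\mathcal M$ is. ∎

### 3.2. Smoothness is necessary

**Proposition 3.1.** *Let $A\subset\mathbb R^m\times\mathbb R^n$ be bounded and definable in any o-minimal structure. For every $k$, the function $t\mapsto\operatorname{vol}_n(A_t)$ is $C^k$ outside a closed nowhere dense definable set.*

*Proof.* Apply Pawłucki's strict triangulation theorem [P] to a closed box containing $A$. It gives a finite simplicial complex $T$ in $\mathbb R^{m+n}$ and a definable homeomorphism $\theta$ from $|T|$ onto the box, with three properties:

- $\theta$ extends to a $C^{k+2}$ map near $|T|$;
- $\theta$ is a $C^{k+2}$ embedding on each open simplex;
- $A$ is a union of images of open simplices.

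Let $u$ consist of the first $m$ components of $\theta$. Let $\Sigma$ be the closure of the set of critical values of the restrictions of $u$ to open simplices. By the definable Sard theorem, $\Sigma$ is definable and nowhere dense.

For $t\notin\Sigma$, simplices of dimension less than $m+n$ contribute null sets to $A_t$. A top-dimensional simplex $\Delta$ whose interior maps into $A$ contributes
$$\pm\int_{\Delta\cap u^{-1}(t)}\theta^*(dx_1\wedge\dots\wedge dx_n),$$
with a sign independent of $t$. Near each point of this compact fibre, $u$ and the barycentric coordinates vanishing at that point extend to a $C^{k+2}$ coordinate system. In these coordinates the fibre is a fixed orthant. A partition of unity and differentiation under the integral sign finish the proof. ∎

### 3.3. Two further examples

**Definable metric spaces.** Take $m=1$, let $F,h$ be as in Theorem A, and let $c>\max|h|$. Equip
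$$X=\{(t,x,y)\in[0,1]^2\times\mathbb R:-c\le y\le h(t,x)\}$$
with the metric given by the norm $\max(|t|,\delta|x|,\delta|y|)$, where $\delta>0$ is small. For $1/2\le r\le1$, the closed ball of radius $r$ about $(0,0,-c)$ is $X\cap\{t\le r\}$. Its three-dimensional Hausdorff measure is a constant multiple of $\int_0^r(F(t)+c)\,dt$. So, although Hausdorff dimension is definable [MW], the Hausdorff measure of balls need not be definable in any o-minimal structure.

**An explicit counterexample over $\mathbb R_{\mathrm{an},\exp}$.** Theorem A does not apply to $\mathcal M=\mathbb R_{\mathrm{an}}$, whose language is uncountable. However, a counterexample to van den Dries's question expanding $\mathbb R_{\mathrm{an}}$ can be extracted from Rolin–Sanz–Schäfke [RSS].

Put $\lambda=1-i$. They prove that $(\mathbb R_{\mathrm{an}},w)$ is o-minimal for every solution $w:(0,1]\to\mathbb C$ of $x^2w'=\lambda w-x$. By [Sp], so is $(\mathbb R_{\mathrm{an}},w,\exp)$. Choose the solution
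$$w(x)=e^{-\lambda/x}+\int_0^\infty\frac{e^{-u/x}}{\lambda-u}\,du.$$
Then
$$\sin(1/x)=\int_0^\infty e^{(1-u)/x}\operatorname{Im}\Bigl(\frac{w(x)}x-\frac1{\lambda-u}\Bigr)du\qquad(0<x\le1),$$
and the integrand is definable in that structure.

## 4. A nowhere analytic integral

The substitution $x=e^{-u}$ gives
$$G(\beta,a)=\int_0^\infty\frac{e^{-u}\,du}{1-ae^{-u^\beta}}=\sum_{n\ge0}K(\beta,n)\,a^n,$$
where
$$K(\beta,z)=\int_0^\infty e^{-u-zu^\beta}du=\sum_{j\ge0}\frac{\Gamma(1+\beta j)}{j!}(-z)^j.\tag{4}$$
For real $\beta\in(0,1)$, the function $G(\beta,\cdot)$ extends holomorphically to $|a|<1$, with $|G|\le1/(1-|a|)$. The function $K$ is holomorphic for $0<\operatorname{Re}\beta<1$ and $z\in\mathbb C$, and (4) holds there.

**Lemma 4.1.** *For each $\sigma\in(0,1)$ there are complex numbers $\beta_n\to\sigma$ such that $\frac1n\log|K(\beta_n,n)|\to\infty$.*

*Proof.* Let $\beta=\sigma-i\tau$ with $\tau>0$ small. Define a real number $N>0$, and then $z$, by
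$$\tau\log N=\pi+\operatorname{Im}(\beta\log\beta),\qquad z=-N^{1-\beta}\beta^{-\beta}.$$
The first equation says that $N^{1-\beta}\beta^{-\beta}$ has argument $\pi$. So $z=N^{1-\sigma}|\beta^{-\beta}|$ is real and positive. It is continuous in $\tau$ and tends to $\infty$ as $\tau\to0$. Hence for all large integers $n$ we can choose $\tau_n\to0$ with $z=n$.

Put $H(x)=x\log x-x+1$. By Stirling's formula, uniformly for $\beta$ near $\sigma$, the term of (4) with index $j\ge1$ equals
$$\sqrt\beta\,(eN/j)^{(1-\beta)j}\bigl(1+O(1/j)\bigr)=\sqrt\beta\,e^{(1-\beta)N}e^{-(1-\beta)NH(j/N)}\bigl(1+O(1/j)\bigr).$$

Write $j=N+y\sqrt N$. As $N\to\infty$, we have $NH(j/N)\to y^2/2$ locally uniformly in $y$. Also $NH(j/N)\ge c\min(y^2,|y|)$ for $N\ge1$, with an absolute constant $c>0$. The term $j=0$ equals $1$ and is negligible. Dominated convergence for the Riemann sums gives
$$\frac{K(\beta,z)}{\sqrt N\,e^{(1-\beta)N}}\longrightarrow\sqrt\sigma\int_{\mathbb R}e^{-(1-\sigma)y^2/2}\,dy>0\qquad(\tau\to0).$$
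Thus $\log|K(\beta,z)|\sim(1-\sigma)N$. Since $N$ is comparable to $z^{1/(1-\sigma)}$, the lemma follows. ∎

**Proof of Theorem C.** Let $\Delta\subset\{0<\operatorname{Re}\beta<1\}$ be an open disc with rational centre $\sigma\in(0,1)$ and rational radius, and let $B\in\mathbb N$. Let $A(\Delta,B)$ be the set of $a\in(0,1)$ for which $G(\cdot,a)$ extends holomorphically from $\Delta\cap\mathbb R$ to $\Delta$, with modulus at most $B$.

By Montel's theorem, each $A(\Delta,B)$ is closed in $(0,1)$. If $G(\cdot,a)$ is analytic somewhere, then $a$ lies in one of these countably many sets. So it suffices to show that none of them contains an interval. We use Bernstein's classical argument for separately analytic functions.

Suppose that $J=[a_0,a_1]\subset A(\Delta,B)$, where $0<a_0<a_1<\rho<1$. Choose $\delta,\eta>0$ such that $\sigma+\delta\cos\theta\in\Delta$ whenever $|\operatorname{Im}\theta|\le\eta$. For $l\in\mathbb Z$, let $\gamma_l(a)$ be the $l$th Fourier coefficient of $\theta\mapsto G(\sigma+\delta\cos\theta,a)$. It is holomorphic for $|a|<1$, and
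$$|\gamma_l(a)|\le\frac1{1-\rho}\quad(|a|\le\rho),\qquad|\gamma_l(a)|\le Be^{-\eta|l|}\quad(a\in J).$$

Apply the two-constants theorem in $\{|a|<\rho\}\setminus J$. On the circle $|a|=r$, where $r=a_0/2$, the harmonic measure of $J$ is at least some $\omega\in(0,1)$. Hence $|\gamma_l(a)|\le B'e^{-\omega\eta|l|}$ on this circle, with $B'$ independent of $l$.

By Cauchy's estimate, the $l$th Fourier coefficient of $K(\sigma+\delta\cos\theta,n)$ has modulus at most $B'r^{-n}e^{-\omega\eta|l|}$. Summing the Fourier series and using the identity theorem, we get
$$|K(\sigma+\delta\cos\theta,n)|\le B''r^{-n}\qquad(|\operatorname{Im}\theta|\le\omega\eta/2),$$
with $B''$ independent of $n$. The points $\sigma+\delta\cos\theta$ cover a complex neighbourhood of $\sigma$. This contradicts Lemma 4.1. ∎

## 5. Volumes are approximately definable

Let $\mathcal R$ and $\mathcal M$ be as in Theorem D, and let $\Lambda$ be the field of powers of $\mathcal R$. Give $\mathcal R$ a symbol for every definable function, including all real constants. We use two known results.

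**(T)** [DS2, Theorem B]. The structure $(\mathcal R,\exp,\log)$ is o-minimal, has quantifier elimination, and is universally axiomatizable. Consequently its definable functions are piecewise given by terms.

**(V)** The valuation inequality of Wilkie and van den Dries [D2]. Let $K\subset E$ be elementary extensions of $\mathcal R$. Suppose that $E$ is generated over $K$ by finitely many elements under $\mathcal R$-definable closure. Let $v$ be the valuation whose ring is the convex hull of $\mathbb R$. Then $v(E^\times)/v(K^\times)$ is finite-dimensional over $\Lambda$.

Work in a sufficiently saturated elementary extension $\mathcal U$ of $(\mathcal R,\exp,\log)$. Fix $t\in\mathcal U^m$ and put $K=\operatorname{dcl}(t)$, so $\mathbb R\subset K$. Fix $x\notin K$ and put $L=\operatorname{dcl}(K,x)$.

Every $K$-definable property of $x$ holds on an open interval containing $x$ with endpoints in $K\cup\{\pm\infty\}$. The elements of $L$ are the values at $x$ of $K$-definable functions, and differentiating these functions defines a derivation $a\mapsto a'$ on $L$. Put $a^\dagger=a'/a$.

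We use the following notation:

- $a\preceq b$ if $|a|\le C|b|$ for some real $C$;
- $a\prec b$ if $|a|<c|b|$ for all real $c>0$;
- $a\asymp b$ if $a\preceq b\preceq a$;
- $a\sim b$ if $a-b\prec b$.

Call $a\in L^\times$ **essential** if $v(a)\notin v(K^\times)$. If $a\ne0$ is not essential, then $a\sim c$ for some $c\in K^\times$, because $\mathbb R\subset K$.

**Lemma 5.1.** *If $a$ is essential and $u\preceq1$, then $a^\dagger\ne0$ and $u'\prec a^\dagger$.*

*Proof.* Otherwise there is a real $C$ with $|a^\dagger|\le C|u'|$ and $|u|\le C$. View $a$ and $u$ as $K$-definable functions. These inequalities hold on a $K$-definable interval containing $x$ on which both functions are $C^1$, $u$ is monotone and $a\ne0$. Pick $x_0\in K$ in this interval. The mean value theorem gives
$$\bigl|\log|a(x)|-\log|a(x_0)|\bigr|\le2C^2.$$
So $a(x)\asymp a(x_0)\in K^\times$, a contradiction. ∎

The next lemma adapts Rosenlicht's asymptotic integration in Hardy fields [Ro] to functions with parameters.

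**Lemma 5.2.** *For every $f\in L^\times$ there is $g\in L$ with $g'\sim f$. One can take $g$ of the form $cx$, $cb$ or $c\log|b|$, where $c\in K$ and $b\in\mathbb Q(f,f',f'',\dots)$.*

*Proof.* If $f$ is not essential, take $g=cx$. Otherwise put $b_0=f$. Given an essential $b_j$, put $b_{j+1}=f/b_j^\dagger$. Then
$$b_{j+1}'=f\,b_{j+1}^\dagger/b_j^\dagger.$$
We are done in each of the following cases.

1. $b_{j+1}$ is not essential. Then $f\sim cb_j^\dagger=(c\log|b_j|)'$ for some $c\in K$.
2. $b_{j+1}^\dagger\asymp b_j^\dagger$. Then $f\sim(cb_{j+1})'$ for some real $c$.
3. $b_j^\dagger\prec b_{j+1}^\dagger$. Put $u=b_j^\dagger/b_{j+1}^\dagger\prec1$. By Lemma 5.1, $(ub_{j+1})'=f+fu'/b_j^\dagger\sim f$.

Suppose that none of these cases ever occurs. Then all $b_j$ are essential and $b_0^\dagger\succ b_1^\dagger\succ\cdots$.

The values $v(b_j)$ are then $\Lambda$-linearly independent modulo $v(K^\times)$. Indeed, suppose that a finite product $u=c\prod_j|b_j|^{\lambda_j}$, with $c\in K^\times$, satisfies $u\asymp1$. If $i$ is the least index with $\lambda_i\ne0$, then
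$$u'\asymp u^\dagger=\sum_j\lambda_jb_j^\dagger\asymp b_i^\dagger,$$
contrary to Lemma 5.1.

By (T), $f$ is the value of a term at $(t,x)$. Let $E$ be the $\mathcal R$-definable closure of $K$, $x$, and the values of all subterms. We claim that $E$ is closed under the derivation.

If $\varphi$ is $\mathcal R$-definable and $a$ is a tuple from $L$, then $\varphi(a)'$ lies in the $\mathcal R$-definable closure of $(a,a')$. This follows from the chain rule on a cell containing $a$ on which $\varphi$ is $C^1$. Also $(\exp a)'=a'\exp a$ and $(\log a)'=a'/a$. By induction on subterms, the derivative of each generator of $E$ lies in $E$. The chain rule then proves the claim.

So all $b_j$ lie in $E$. Their independence contradicts (V). ∎

**Proof of Theorem D.** By Tonelli's theorem and induction we may assume $n=1$. Where $\{x:f(t,x)=\infty\}$ has interior, put $g(t)=\infty$. For the other $t$ this set is finite and can be ignored. So we may assume that $f$ takes finite values. Fix a real $0<\delta<1$.

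Let $\Xi$ be the countable family of functions $\gamma(t,c,x)$ of the forms $cx$, $cb$ and $c\log|b|$. Here $b$ is a rational expression over $\mathbb Q$ in $f$ and its $x$-derivatives, and $\gamma$ is set to $0$ where it is undefined. These functions are $\mathcal M$-definable. Call an open interval *good for $(t,\gamma,c)$* if $\gamma(t,c,\cdot)$ is $C^1$ on it and satisfies
$$|\partial_x\gamma(t,c,x)-f(t,x)|\le\delta f(t,x)$$
throughout the interval.

Let $t\in\mathcal U^m$ and $K=\operatorname{dcl}(t)$. By Lemma 5.2, every $x\notin K$ lies in a $K$-definable interval that is good for some $\gamma\in\Xi$ and $c\in K$. (If $f(t,x)=0$, take $c=0$.) These intervals and the points of $K$ cover $\mathcal U$. By saturation, finitely many of them do.

So there are $\mu\in\mathbb N$ and a finite $\Xi_0\subset\Xi$ for which $t$ has the following first-order property:

> The line can be cut at no more than $\mu$ points into open intervals, each of which is good for $(t,\gamma,c)$ for some $\gamma\in\Xi_0$ and some $c$.

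By saturation again, one pair $(\mu,\Xi_0)$ works for all $t\in\mathcal U^m$. It therefore works for all $t$ in the real structure. The property is expressible in $\mathcal M$. By definable choice, the cut points, the functions $\gamma\in\Xi_0$ and the constants $c$ can be chosen $\mathcal M$-definably in $t$.

On each interval the chosen $\gamma$ is nondecreasing. Let $g_0(t)\in[0,\infty]$ be the sum of the increments of these functions over their intervals, computed as limits at the endpoints. Then $g_0$ is $\mathcal M$-definable, and
$$(1-\delta)\int f(t,x)\,dx\le g_0(t)\le(1+\delta)\int f(t,x)\,dx.$$
Take $g=g_0/(1+\delta)$ with $\delta$ sufficiently small. ∎

**Corollary 5.3.** *In Theorem D, suppose that $m=1$ and that $V(t)=\int f(t,x)\,dx$ is finite and positive for large $t$. Then $V$ is asymptotic at $+\infty$ to an $\mathcal M$-definable function.*

*Proof.* Let $g_\varepsilon$ be given by Theorem D. For large $t$, the definable function $g_\varepsilon/g_1$ lies between two positive constants, so it has a positive finite limit. Hence the upper and lower limits of $V/g_1$ differ by a factor of at most $1+\varepsilon$. Since $\varepsilon$ is arbitrary, $V/g_1$ has a positive finite limit. ∎
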